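# Eigenvaluations and dynamical degrees near isolated singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study dominant holomorphic self-maps of normal isolated singularities of any dimension $d$. When the dual complex has no odd rational cohomology, we show that an iterate has an eigenvaluation, that the attraction rates grow purely exponentially, and that the first dynamical degree is an algebraic integer. At a smooth point it is a weak Perron number of degree at most $d$. The topological hypothesis cannot be dropped: we construct a threefold germ with transcendental first dynamical degree. For surfaces, we remove the quotient singularities from the stable models of Gignac and Ruggiero by passing to the second iterate, and we show that this passage is sometimes necessary.

## Introduction

Let $(X,x_0)$ be a germ of a normal complex space of dimension $d\ge2$, smooth outside $x_0$, with local ring $(R,\mathfrak m)$. Let $f\colon(X,x_0)\to(X,x_0)$ be a dominant holomorphic germ. The *attraction rate* $c(f^n)$ is the largest integer $c$ with $(f^n)^*\mathfrak m\subset\mathfrak m^c$. The *first dynamical degree* is $c_\infty(f)=\lim c(f^n)^{1/n}$.

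In dimension two these quantities are well understood, through the action $f_*\nu=\nu\circ f^*$ on valuations. On $(\mathbb C^2,0)$, Favre and Jonsson [FJ07] constructed an eigenvaluation. They deduced that $c_\infty(f)$ is a quadratic integer and that $c(f^n)/c_\infty(f)^n$ is bounded away from zero. Building on [GR14], Gignac and Ruggiero [GR21] classified the valuative dynamics on all normal surface singularities, constructed stable models, and showed that $c_\infty(f)$ is still a quadratic integer. Recently Shibata [Shi26] extended the Favre–Jonsson theorem to all two-dimensional regular local rings.

These works rely on the valuation space being a tree or a graph, and we know of no general result for $d\ge3$. The closest ones concern endomorphisms of affine varieties, whose first dynamical degree is an algebraic number under the gap condition $\lambda_1^2>\lambda_2$ [DF21, AX26].

We begin with surfaces. A modification $\pi\colon X_\pi\to X$ is *geometrically stable* for $f$ if, for every exceptional prime $D$, the image $f_\pi^n(D)$ is an indeterminacy point of the lift $f_\pi$ for only finitely many $n$. Theorem A of [GR21] gives such models with cyclic quotient singularities. Smoothness for an unspecified iterate is announced in [GR21, §7], but the contraction estimate it requires is left open at the end of §7.2 there. We settle this in optimal form.

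**Theorem A.** *Let $f$ be a dominant non-invertible germ on a normal surface singularity, other than a finite germ at a cusp. Then every modification is dominated by a smooth model which is geometrically stable for $f^2$. In general $f^2$ cannot be replaced by $f$, even when $f$ is not finite.*

Our central results hold in every dimension. Let $\Delta_X$ be the dual complex of a resolution of $(X,x_0)$, and let $b$ be the sum of its Betti numbers. Consider the condition
$$H^{i}(\Delta_X,\mathbb Q)=0\quad\text{for all odd } i. \tag{H}$$
It holds with $b=1$ at smooth points and at isolated rational singularities. It also holds at every isolated Cohen–Macaulay singularity of odd dimension (see §1.1).

**Theorem B.** *Assume* (H). *Then $c_\infty(f)$ is finite, and there is an integer $1\le k\le b$ such that $g=f^k$ and $\lambda=c_\infty(f)^k$ have the following properties.*

1. *For some quasimonomial valuation $\nu_0$, the sequence $\lambda^{-n}g^n_*\nu_0$ increases to a semivaluation $\nu_\star$ with $g_*\nu_\star=\lambda\nu_\star$.*
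2. *For every quasimonomial valuation $\nu$ there is $C\ge1$ such that, for all $\phi\in R$,*
$$C^{-1}\nu_\star(\phi)\le\liminf_n\frac{\nu(\phi\circ g^n)}{\lambda^n}\le\limsup_n\frac{\nu(\phi\circ g^n)}{\lambda^n}\le C\nu_\star(\phi).$$

Thus quasimonomial orbits accumulate only at bounded angular distance from the eigenvaluation $\nu_\star$. We do not prove that they converge when $d\ge3$.

**Theorem C.** *Assume* (H), *and let $k$ be as in Theorem B. Then $c_\infty(f)^k$ is an algebraic integer of degree at most $d$. Moreover, there is $\delta>0$ with $\delta\,c_\infty(f)^n\le c(f^n)\le c_\infty(f)^n$ for all $n$.*

At a smooth point more is true. A *weak Perron number* is an algebraic integer $\lambda\ge1$ whose conjugates all have modulus at most $\lambda$.

**Theorem D.** *Let $f\colon(\mathbb C^d,0)\to(\mathbb C^d,0)$ be dominant. There is a quasimonomial valuation $\mu$ with $\mu((f^n)^*\mathfrak m)=c_\infty(f)^n$ for all $n\ge0$, and $c_\infty(f)$ is a weak Perron number of degree at most $d$. In particular, the first dynamical degrees of germs on $(\mathbb C^d,0)$ form a discrete set.*

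The degree bound is attained by $(z_2,\dots,z_d,z_1^2)$. For surfaces, $c_\infty(f)$ is an algebraic integer whether or not (H) holds [GR21, Theorem E]. This fails in dimension three.

**Theorem E.** *There is a dominant germ $f$ on a normal isolated threefold singularity such that $c_\infty(f)$ is transcendental.*

Transcendental dynamical degrees of rational maps were discovered by Bell, Diller and Jonsson [BDJ20], by a different mechanism.

To prove Theorems B and C, we compose $f_*$ with the retraction onto a skeleton, as in [GR21, §5.1]. The Lefschetz theorem replaces the contraction argument used there. The eigenvalue of a periodic point is an algebraic integer, by the value group argument of [Jon15, §8.5]. These eigenvalues only approximate the dynamical degree. The key new point is that they lie in a finite set independent of the skeleton.

Section 1 recalls the facts we need on valuations. Section 2 proves Theorems B and C, and §3 proves Theorem D. Stable models are constructed in §4, Theorem E is proved in §5, and §6 contains examples and remarks. Section numbers of [GR21] refer to its arXiv version.

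## 1. Isolated singularities and their valuation spaces

A *semivaluation* is a map $\nu\colon R\to[0,+\infty]$, zero on $\mathbb C^*$, with $\nu(\phi\psi)=\nu(\phi)+\nu(\psi)$, $\nu(\phi+\psi)\ge\min\{\nu(\phi),\nu(\psi)\}$ and $0<\nu(\mathfrak m)<\infty$. Here the value on an ideal is the minimum of the values on its elements. We call $\nu$ *normalized* if $\nu(\mathfrak m)=1$, and a *valuation* if it is finite on $R\setminus\{0\}$. Order and convergence are pointwise. Since $f^*$ is injective, $f_*$ sends valuations to valuations. It preserves the order.

### 1.1. Good resolutions and skeleta

A *good resolution* is a blowup $\pi\colon X_\pi\to X$ of an $\mathfrak m$-primary ideal such that $X_\pi$ is smooth, $\mathfrak m\mathcal O_{X_\pi}$ is invertible, and the exceptional primes $E_i$ have simple normal crossings and connected intersections. By Hironaka's theorem, finitely many $\mathfrak m$-primary ideals can be principalized by a good resolution dominating any given one. We view $\pi$ as a morphism to $\operatorname{Spec}R$, so that local equations lie in $\operatorname{Frac}R$.

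Let $w=(w_i)\ne0$ be nonnegative weights with $\bigcap_{w_i>0}E_i\ne\emptyset$. They define a monomial valuation $\nu_w$ at the generic point of this intersection, and such valuations are called *quasimonomial*. They form a cone $\hat\Delta_\pi$, whose normalized elements form the dual complex $\Delta_\pi$.

For a semivaluation $\mu$, let $r_\pi\mu=\nu_w$, where $w_i$ is the value of $\mu$ on a local equation of $E_i$ at the center of $\mu$. We use the following standard facts [JM12, §§3–4].

- For $\phi\in R\setminus\{0\}$, the value $\nu_w(\phi)$ is continuous in $w$ and belongs to $\sum\mathbb Nw_i$. The value group of $\nu_w$ is $\sum\mathbb Zw_i$, which is free of rank at most $d$.
- The map $r_\pi$ is continuous, and $r_\pi\mu\le\mu$. Equality holds on every $\mathfrak m$-primary ideal principalized by $\pi$.

In particular, if $\mathfrak a$ is any ideal and $\pi$ principalizes $\mathfrak a+\mathfrak m^M$, then
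$$\min\{r_\pi\mu(\mathfrak a),M\mu(\mathfrak m)\}=\min\{\mu(\mathfrak a),M\mu(\mathfrak m)\}.\tag{1.1}$$

The homotopy type $\Delta_X$ of $\Delta_\pi$ does not depend on $\pi$ [Ste06, Thu07], so it is trivial at a smooth point. The group $H^i(\Delta_X,\mathbb Q)$ vanishes for all $i>0$ at a rational singularity, and for $0<i<d-1$ at a Cohen–Macaulay singularity [ABW13]. These results apply here because isolated singularities are algebraizable.

### 1.2. Attraction rates

Put $\operatorname{ord}(\phi)=\sup\{c:\phi\in\mathfrak m^c\}$, so that $\operatorname{ord}\le\mu$ for every normalized $\mu$. By Izumi's theorem [Izu85, Ree89], every divisorial valuation is bounded by a multiple of $\operatorname{ord}$. The same then holds for quasimonomial valuations, by increasing the weights to integers. Hence any two quasimonomial valuations are bounded by multiples of each other.

Let $\mathfrak a_n$ be the ideal generated by $(f^n)^*\mathfrak m$. Since $c(f^{n+m})\ge c(f^n)c(f^m)$, we have $c_\infty(f)=\sup_n c(f^n)^{1/n}\in[1,+\infty]$. For each normalized quasimonomial $\nu$ there is a constant $C_\nu$ with
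$$c(f^n)\le\nu(\mathfrak a_n)\le C_\nu\,c(f^n)\qquad(n\ge0).\tag{1.2}$$
So our definition of $c_\infty(f)$ agrees with that of [GR21].

## 2. Dynamics on valuation spaces

### 2.1. Periodic points on skeleta

The map $G_\pi=r_\pi\circ f_*\colon\hat\Delta_\pi\to\hat\Delta_\pi$ is continuous and homogeneous. It induces a continuous map $F_\pi\colon\Delta_\pi\to\Delta_\pi$.

**Lemma 2.1.** *Assume* (H). *There is $1\le k\le b$ such that every good resolution is dominated by one for which $F_\pi^k$ has a fixed point.*

*Proof.* Let $\eta_1,\dots,\eta_b$ be the eigenvalues of $F_\pi$ on $H^*(\Delta_\pi,\mathbb C)$. One of them equals $1$. By (H), the Lefschetz number of $F_\pi^k$ is $\sum_j\eta_j^k$. By Newton's identities, this cannot vanish for all $k=1,\dots,b$. So for each $\pi$, some $F_\pi^k$ with $k\le b$ has a fixed point. Good resolutions form a directed set, so one value of $k$ works for a cofinal family. ∎

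Fix such a $k$, and put $g=f^k$.

### 2.2. Finiteness of the eigenvalues

**Lemma 2.2.** *There is a finite set $\mathcal P\subset\mathbb Z^{d+1}\setminus\{0\}$ such that every valuation $\nu$ satisfies $\sum_{j=0}^d p_j\,\nu(\mathfrak a_{kj})=0$ for some $p\in\mathcal P$.*

*Proof.* Take a log resolution over $\operatorname{Spec}R$ of the nonzero ideal $\mathfrak a_0\mathfrak a_k\cdots\mathfrak a_{kd}$. It need not be an isomorphism outside $x_0$. Each $\mathfrak a_{kj}$ becomes the ideal of a divisor $\sum_i m_{ij}D_i$, where $\sum D_i$ has simple normal crossings.

The center of $\nu$ lies on the $D_i$ with $i$ in a set $I$ of at most $d$ elements, and $\nu(\mathfrak a_{kj})=\sum_{i\in I}m_{ij}\nu(D_i)$. The $d+1$ vectors $(m_{ij})_{i\in I}$ satisfy a nontrivial integer relation. Choose one such relation for each of the finitely many sets $I$. ∎

Put $\Lambda=\max_{p\in\mathcal P}\sum_j|p_j|$.

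**Proposition 2.3.** *Let $N\ge d$ and $M>\Lambda^{kN}$, and suppose that $\pi$ principalizes $\mathfrak a_n+\mathfrak m^M$ for all $n\le kN$. Let $\nu\in\Delta_\pi$ satisfy $G_\pi^k\nu=\lambda\nu$. Then:*

1. *$g_*\nu\ge\lambda\nu$;*
2. *$\lambda$ is an algebraic integer of degree at most $d$;*
3. *$1\le\lambda\le\Lambda$;*
4. *$\nu(\mathfrak a_{kn})=\lambda^n$ for $0\le n\le N$.*

*In particular, $\lambda$ is a root of $\sum_jp_jt^j$ for some $p\in\mathcal P$.*

*Proof.* Put $\nu_j=G_\pi^j\nu$ and $s_j=\nu_j(\mathfrak m)$.

(1) We have $f_*\nu_j\ge\nu_{j+1}$, and $f_*$ preserves the order. So $f_*^k\nu\ge\nu_k=\lambda\nu$.

(2) The weights of $\nu_{j+1}$ are values of $\nu_j$ on elements of $\operatorname{Frac}R$. Hence the value groups of the $\nu_j$ decrease. The value group $\Gamma$ of $\nu$ therefore satisfies $\lambda\Gamma\subset\Gamma$, and $\Gamma$ is nonzero and free of rank at most $d$.

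(3) We have $s_{j+1}=\nu_j(\mathfrak a_1)\ge s_j$, so $\lambda\ge1$. By (1), the numbers $c_j=\nu(\mathfrak a_{kj})$ satisfy $c_{j+1}\ge\lambda c_j$. Take the relation $p$ given by Lemma 2.2, and let $j\ge1$ be the largest index with $p_j\ne0$. Then
$$\lambda c_{j-1}\le c_j\le\sum_{i<j}|p_i|c_i\le\Lambda c_{j-1}.$$

(4) The sequence $(s_j)$ is nondecreasing and $s_{j+k}=\lambda s_j$. So $s_{j+n}\le\Lambda^ns_j<Ms_j$ for $n\le kN$.

We show by induction on $n\le kN$ that $\nu_j(\mathfrak a_n)=s_{j+n}$ for all $j$. This is clear for $n=0$. Assume it for some $n<kN$, and put $\mu=f_*\nu_j$. Then
$$r_\pi\mu(\mathfrak a_n)=s_{j+1+n}<Ms_{j+1}=M\mu(\mathfrak m).$$
By (1.1), $\nu_j(\mathfrak a_{n+1})=\mu(\mathfrak a_n)=s_{j+n+1}$. This completes the induction, and (4) is the case $j=0$.

The last assertion follows from (4) and Lemma 2.2. ∎

### 2.3. Construction of an eigenvaluation

*Proof of Theorems B and C.* For each $N\ge d$, Lemma 2.1 gives a pair $(\nu^{(N)},\lambda_N)$ as in Proposition 2.3. Part (1) gives $\nu^{(N)}(\mathfrak a_{kn})\ge\lambda_N^n$ for all $n$. With part (4) and (1.2), this yields
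$$c(g^N)^{1/N}\le\lambda_N\le c_\infty(g).$$
So $\lambda_N\to c_\infty(g)=c_\infty(f)^k$. But the $\lambda_N$ lie in a finite set. Hence $\lambda=c_\infty(f)^k$ is finite and equals $\lambda_N$ for large $N$. In particular it is an algebraic integer of degree at most $d$.

Let $\nu_0=\nu^{(N)}$ for such an $N$. Then $g_*\nu_0\ge\lambda\nu_0$, and
$$\lambda^n\le\nu_0(\mathfrak a_{kn})\le C_{\nu_0}c(g^n)\le C_{\nu_0}\lambda^n.\tag{2.1}$$
Since $c(f^n)$ is nondecreasing in $n$, Theorem C follows.

The valuations $\lambda^{-n}g_*^n\nu_0$ increase with $n$, and by (2.1) their values on $\mathfrak m$ are bounded. Their limit $\nu_\star$ is therefore a semivaluation, and $g_*\nu_\star=\lambda\nu_\star$. Finally, any quasimonomial $\nu$ satisfies $C^{-1}\nu_0\le\nu\le C\nu_0$ for some $C$. Applying $\lambda^{-n}g^n_*$ gives the second part of Theorem B. ∎

Condition (H) was used only in Lemma 2.1. The conclusion of that lemma also holds, with $k=1$, for every non-finite surface germ [GR21, §5.1].

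## 3. Dynamics at a smooth point

Let $(X,x_0)=(\mathbb C^d,0)$, so that $k=1$. Put $\lambda=c_\infty(f)$ and $T=\lambda^{-1}f_*$. Rescale $\nu_0$ so that $\nu_\star(\mathfrak m)=1$, and choose coordinates with $\nu_\star(z_j)=1$ for all $j$.

By Abhyankar's inequality, the graded ring of $\nu_\star$ has finite transcendence degree over $\mathbb C$. Choose $\phi_1,\dots,\phi_s\in\mathfrak m$ whose initial forms are a transcendence basis. Call a valuation $\mu$ *adapted* if $\mu\le\nu_\star$ and $\mu(\phi_i)=\nu_\star(\phi_i)$ for all $i$.

**Lemma 3.1.** *Let $\psi\in R$ satisfy $\nu_\star(\psi)<\infty$. There are $Q\in R$ and $\gamma<\nu_\star(Q)$ such that every adapted $\mu$ with $\mu(Q)>\gamma$ satisfies $\mu(\psi)=\nu_\star(\psi)$.*

*Proof.* The initial form of $\psi$ satisfies a nontrivial homogeneous relation over those of the $\phi_i$. Let $\gamma$ be its degree. Lifting it gives $Q=\sum_jP_j(\phi)\psi^j$ with $\nu_\star(Q)>\gamma$. Here each nonzero $P_j$ is weighted homogeneous of degree $\gamma_j=\gamma-j\nu_\star(\psi)$.

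For adapted $\mu$ we have $\gamma_j\le\mu(P_j(\phi))\le\nu_\star(P_j(\phi))=\gamma_j$. If $\mu(\psi)=\nu_\star(\psi)-\eta$ with $\eta>0$, the nonzero terms of $Q$ have the distinct values $\gamma-j\eta$. Then $\mu(Q)\le\gamma$. ∎

**Lemma 3.2.** *For each $\epsilon>0$, we have $r_\pi\nu_\star\ge(1-\epsilon)\nu_0$ for all sufficiently high $\pi$.*

*Proof.* Let $I_t=\{\phi:\nu_0(\phi)\ge t\}$. By the uniform approximation theorem for Abhyankar valuations [ELS03, Theorem A], there is $e$ such that $I_{t\ell}\subset I_{t-e}^\ell$ for all $\ell\in\mathbb N$ and all $t$ in the value group. The theorem applies because $\nu_0$ and its $\mathfrak m$-primary valuation ideals come from $\mathbb C[z]$.

Take $t>0$ large, so that $t-e>(1-\epsilon)t$. Let $\pi$ principalize $I_{t-e}$, and put $\mu=r_\pi\nu_\star$. Then $\mu(I_{t-e})=\nu_\star(I_{t-e})\ge t-e$. For $\phi\ne0$ and $\ell=\lfloor n\nu_0(\phi)/t\rfloor$, we have $\phi^n\in I_{t-e}^\ell$. So $n\mu(\phi)\ge\ell(t-e)$. Now let $n\to\infty$. ∎

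*Proof of Theorem D.* Apply Lemma 3.1 to the functions $f^*\phi_i$ and $z_j$. This gives finitely many pairs $(Q_l,\gamma_l)$. Choose $m$ and $\epsilon>0$ with $(1-\epsilon)T^m\nu_0(Q_l)>\gamma_l$ for all $l$.

By Lemma 3.2 and (1.1), for high enough $\pi$ the valuation $\mu=r_\pi\nu_\star$ satisfies $(1-\epsilon)\nu_0\le\mu\le\nu_\star$. It also agrees with $\nu_\star$ on the $(f^m)^*\phi_i$ and on the $(f^n)^*z_j$ for $n<m$.

For $n\ge m$ we have $(1-\epsilon)T^m\nu_0\le T^n\mu\le\nu_\star$, so $T^n\mu(Q_l)>\gamma_l$ for all $l$. The valuation $T^m\mu$ is adapted. If $T^n\mu$ is adapted, then by Lemma 3.1 it agrees with $\nu_\star$ on the $f^*\phi_i$ and the $z_j$. In particular $T^{n+1}\mu$ is adapted. By induction, $\mu((f^n)^*z_j)=\lambda^n$ for all $j$ and all $n\ge0$.

Let $w_i>0$ be the nonzero weights of $\mu$. Then $\lambda^n\in\sum\mathbb Nw_i$ for all $n$. Let $\lambda'$ be a conjugate of $\lambda$. Extend the embedding $\mathbb Q(\lambda)\to\mathbb C$ sending $\lambda$ to $\lambda'$ to a $\mathbb Q$-linear map $\tau\colon\mathbb R\to\mathbb C$. Then
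$$|\lambda'|^n=|\tau(\lambda^n)|\le\lambda^n\max_i\frac{|\tau(w_i)|}{w_i}\qquad(n\ge0),$$
so $|\lambda'|\le\lambda$. Discreteness follows, since only finitely many algebraic integers have bounded degree and bounded conjugates. ∎

## 4. Algebraic stability

In this section $d=2$ and $f$ is non-invertible. We use the notation of [GR21]. Thus $\mathcal V_X$ is the space of normalized semivaluations, $f_\bullet$ is the induced map on it, and $U_\pi(p)$ is the connected open set of semivaluations centered at $p\in X_\pi$. For an exceptional prime $D$, we write $\operatorname{div}_D$ for its valuation, $\nu_D$ for the normalized one, and $\check D$ for the dual divisor. Local coordinates are always chosen in $\operatorname{Frac}R$.

We need the following results of [GR21, §§2, 4 and 7.1], in which $g$ is an iterate of $f$.

- **(S1)** The map $f_\bullet$ does not increase the angular distance, which induces the usual topology on skeleta. There is a set $S=f_\bullet S$ which is a point, a segment without irrational endpoints, or a circle. It is a point if $f$ is not finite, and a circle only for finite germs at cusps. If $S$ is not a point, it is totally invariant and $f_\bullet|_S$ is an isometry. If $g_\bullet$ fixes $S$ pointwise, every quasimonomial $g_\bullet$-orbit converges to a point of $S$.
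- **(S2)** The lift $g_\pi$ is holomorphic at $p$ with value $q$ if and only if $g_\bullet U_\pi(p)\subset U_\pi(q)$.
- **(S3)** The skewness $\alpha(t\operatorname{div}_D)=-t^2\check D^2$ satisfies $\alpha(\nu_{r,s})=-(r\check E+s\check E')^2+rs$ for the monomial valuation $\nu_{r,s}$ at a point of $E\cap E'$.
- **(S4)** Write $g_*\operatorname{div}_D=k_D\operatorname{div}_{D'}$, and let $e_D$ be the degree of $D\to D'$. If $g$ is finite, the sum of $k_De_D$ over the preimages of $\nu_{D'}$ is $\deg g$.

**Theorem 4.1.** *Let $g$ be an iterate of $f$ fixing $S$ pointwise. If $S$ is a single irrational valuation, assume that $g$ is an even iterate. Then every modification is dominated by a good resolution which is geometrically stable for $g$.*

Taking $g=f^2$ gives the first assertion of Theorem A. The second is proved in §6.1. Theorem 4.1 also applies to an iterate of any finite germ at a cusp that does not induce an irrational rotation.

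### 4.1. Local form of the lift

**Lemma 4.2.** *Let $p$ and $q$ be points of two good resolutions, with $q$ in the total image of $p$ under the lift of $g$. If coordinates at $q$ pull back to functions that are holomorphic and vanish at $p$, then the lift is holomorphic at $p$.*

*Proof.* Resolve the indeterminacy. The fiber over $p$ is connected, and the pulled-back coordinates vanish on it. So its image is a connected set in which $q$ is isolated, hence equals $\{q\}$. We conclude by normality. ∎

**Lemma 4.3.** *We have $\alpha(g_*\operatorname{div}_D)\ge k_De_D\,\alpha(\operatorname{div}_D)$. Equality holds if and only if $g$ is finite and $\nu_D$ is the only preimage of $\nu_{D'}$.*

*Proof.* For a suitable holomorphic lift $\tilde g$, the formulas of [GR21, §4.2] read
$$\tilde g_*\check D=k_D\check D'-\sum_Ca_C\check G_C,\qquad \tilde g^*\check D'=\sum_ie_{D_i}\check D_i+L.$$
Here $C$ runs over the contracted curves, $a_C>0$, and the $G_C$ are exceptional primes. The $\nu_{D_i}$ are the divisorial preimages of $\nu_{D'}$, and $L$ has degree zero on every exceptional prime. The projection formula gives
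$$-k_D\check D'^2=\sum_ie_{D_i}(-\check D_i\cdot\check D)+\sum_Ca_C(-\check G_C\cdot\check D').$$
All terms on the right are positive. Multiplying by $k_D$ proves the lemma. ∎

Let $E$ be an exceptional prime with $\nu_E\in S$. Put $\kappa=k_E$, and let $h\colon E\to E$ be the map induced by $g$. Lemma 4.3 gives $\deg h\le\kappa$.

Take $p\in E$ and $q=h(p)$, with coordinates $(x,y)$ at $p$ and $(x',y')$ at $q$ such that $E$ is given by $x=0$ and by $x'=0$. Let $\delta$ be the local degree of $h$ at $p$. Let $\beta\in\mathbb Z$ be the order at $p$ of $(g^*x'/x^\kappa)|_E$.

Blow up $p$ a total of $n$ times, each time on the strict transform of $E$. This gives a point with coordinates $(x/y^n,y)$. A holomorphic germ whose restriction to $E$ has order $a<n$ becomes $y^a$ times a unit there. So for $n$ large and any $n'\ge0$, up to units,
$$g^*\big(x'/y'^{\,n'}\big)=(x/y^n)^\kappa\,y^{\kappa n+\beta-\delta n'},\qquad g^*y'=y^\delta.\tag{4.1}$$
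By Lemma 4.2, after $n$ blowups at $p$ and $n'$ at $q$, the lift is holomorphic at $p$ as soon as $\kappa n+\beta\ge\delta n'$.

We say that $p$ is *along $S$* if the corresponding tangent direction at $\nu_E$ points into $S$.

**Lemma 4.4.** *Let $p_0,\dots,p_{r-1}$ be a cycle of $h$ which is not along $S$. After finitely many blowups over these points, the lift of $g$ is holomorphic at the corresponding points of $E$.*

*Proof.* Let $\delta_i$ and $\beta_i$ be the integers attached to $p_i$. We have $\delta_i\le\deg h\le\kappa$, and we claim that $\prod\delta_i<\kappa^r$.

Suppose not. Then $\deg h=\kappa$. By Lemma 4.3 and (S4), $g$ is finite of degree $\kappa^2$. Replace $g$ by $g^r$ and blow up once. We may then assume that $p=p_0$ is a fixed point with $\delta=\kappa$, lying on a second exceptional prime $E'=\{y=0\}$.

By (4.1), $g_*\nu_{1,t}=\nu_{\kappa+\beta t,\,\kappa t}$ for small $t>0$. For rational $t$, the corresponding prime $D$ has $k_De_D=\kappa^2$, the determinant of this monomial map. By (S4), equality holds in Lemma 4.3:
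$$\alpha(\nu_{\kappa+\beta t,\,\kappa t})=\kappa^2\alpha(\nu_{1,t}).$$
Comparing the coefficients of $t$ by (S3) gives $\beta\check E^2=0$, so $\beta=0$. Thus the normalizations of the $\nu_{1,t}$ are periodic, and they lie in $S$ by (S1). This contradicts the hypothesis and proves the claim.

By the claim, there are reals $s_i>0$ with $\kappa s_i>\delta_is_{i+1}$ for all $i\in\mathbb Z/r$. For large $t$, the integers $n_i=\lfloor ts_i\rfloor$ satisfy $\kappa n_i+\beta_i\ge\delta_in_{i+1}$. Blow up each $p_i$ exactly $n_i$ times and apply (4.1). ∎

### 4.2. Existence of smooth geometrically stable models

*Proof of Theorem 4.1.* We distinguish three cases.

*Case 1: $S$ is a single point which is not quasimonomial.* The model built in [GR21, §7.1, Case 1] is already smooth.

*Case 2: $S=\{\nu_\star\}$ with $\nu_\star$ irrational.* On a high enough resolution, $\nu_\star$ is monomial at a node with coordinates $(x,y)$ and rationally independent weights $w_\star$. Repeatedly blowing up its center produces nodes $p_\sigma$, indexed by regular cones $\sigma$ shrinking to the ray through $w_\star$.

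Every nonzero germ in $(x,y)$ has a unique monomial of least weight. So for small $\sigma$, both $f^*x$ and $f^*y$ are Laurent monomials times units at $p_\sigma$. Their exponents form an integer matrix $M$ with $Mw_\star=\lambda w_\star$. Either $M$ is scalar, or its second eigenvalue $\lambda'$ is the Galois conjugate of $\lambda$. In both cases $M$ is invertible, so $f_*\nu_w=\nu_{Mw}$ for $w$ near $w_\star$.

By (S1), $\nu_\star$ is not repelling, so $|\lambda'|\le\lambda$. Hence the even powers of $M$ map every small cone containing $w_\star$ into itself. By Lemma 4.2, the lift of $g$ is holomorphic at $p_\sigma$ for small $\sigma$. The orbit of every exceptional prime is eventually centered at $p_\sigma$, so this model is geometrically stable.

*Case 3: $S$ contains a divisorial valuation.* Choose $\pi$ dominating the given modification such that $S\cap\Delta_\pi$ is a nonempty union of vertices and closed edges. This is possible because irrational valuations are neither endpoints of $S$ nor branch points of $\mathcal V_X$.

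Let $\nu_E\in S$ be a vertex, and let $p\in E$ be along $S$. Then $U_\pi(p)$ is a connected component of the complement of one or two vertices lying in $S$. These vertices are totally invariant, and $U_\pi(p)$ contains fixed points. So $g_\bullet U_\pi(p)\subset U_\pi(p)$, and $g_\pi$ is holomorphic at $p$ by (S2).

A point that is not along $S$ lies on at most one such $E$. Only finitely many cycles contain indeterminacy points, and we apply Lemma 4.4 to each of them. This does not affect the other cycles. We may thus assume that $g_\pi$ is holomorphic at every periodic point of $h$, for every vertex $\nu_E\in S$.

Let $D$ be an exceptional prime, and let $\mu\in S$ be the limit of $\mu_n=g_\bullet^n\nu_D$. If $\mu$ is not a vertex, its center is a point along $S$. This point is also the center of $\mu_n$ for large $n$, and we are done.

Suppose that $\mu=\nu_E$. We may assume that $\mu_n\ne\nu_E$ for all $n$. For large $n$, the center of $\mu_n$ is then a point $p_n\in E$, and we claim that $p_{n+1}=h(p_n)$. This is clear where $g_\pi$ is holomorphic. At each of the finitely many other points of $E$, it follows from (4.1) with $n'=0$, because $\mu_n(x/y^N)\to\nu_E(x)>0$ for every fixed $N$.

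So $(p_n)$ is eventually injective or eventually periodic. In both cases it eventually avoids the indeterminacy points. ∎

## 5. A transcendental dynamical degree

The construction is modeled on that of cusps [Tsu83]. We use a group of units of non-maximal rank, as Sankaran does for compact manifolds [San89].

### 5.1. The singularity

Let $K=\mathbb Q(\varepsilon)$, where $\varepsilon^3-5\varepsilon^2+6\varepsilon-1=0$. This is the cyclic cubic field of discriminant $49$. Embed it in $\mathbb R^3$ by $x\mapsto(x_1,x_2,x_3)$, with
$$\varepsilon_1\approx3.247,\qquad\varepsilon_2\approx0.198,\qquad\varepsilon_3\approx1.555.$$
Let $N=\mathbb Z[\varepsilon]$, with dual lattice $N^\vee$. The element $\eta=(\varepsilon-1)(\varepsilon-2)$ is a unit with signs $(+,+,-)$.

Define $a,\theta\in(0,1)$ by $\varepsilon_1^a\varepsilon_2^{1-a}=\varepsilon_3$ and $\varepsilon_1^\theta\varepsilon_2^{1-\theta}=1$. On $H=\{x_1>0,\ x_2>0\}$, the functions
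$$s(x)=\frac{x_3}{x_1^ax_2^{1-a}},\qquad q(x)=x_1^\theta x_2^{1-\theta}$$
are multiplicative and invariant under $\Gamma=\langle\varepsilon\rangle$.

Let $C$ be the convex cone generated by all the $\varepsilon^n$ and $\varepsilon^n\eta$. In the plane $x_2=1$, these rays lie on the strictly concave curve $x_3=x_1^a$ and the strictly convex curve $x_3=s(\eta)x_1^a$. So $C$ is the cone over the region between two inscribed polygonal lines, and it has the following properties.

- It is the union of the cones $Q_n=\varepsilon^n\langle1,\varepsilon,\varepsilon\eta,\eta\rangle$. Its closure contains just two more rays, the positive $x_1$- and $x_2$-axes.
- Its two-dimensional faces are the translates of $\langle1,\varepsilon\rangle$ and $\langle\eta,\varepsilon\eta\rangle$. They are regular for $N$, since $\eta$ is a unit.
- The function $s$ is bounded on $C\setminus\{0\}$, and $\operatorname{int}C$ contains all $x\in H$ with $|s(x)|$ small enough.

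Let $W$ be the toric variety of the fan formed by the $Q_n$ and their faces. Let $\mathbb T$ be its torus, and define $\operatorname{Log}\colon\mathbb T\to\mathbb R^3$ by $|\chi^m(z)|=e^{-\langle m,\operatorname{Log}z\rangle}$. The wall $Q_{n-1}\cap Q_n$ defines a compact rational curve $Z_n$. The complement of $Z=\bigcup Z_n$ is smooth, as it is covered by the charts $\mathbb C^2\times\mathbb C^*$ of the faces of $C$.

The cone $P_n=Q_{n-1}\cup Q_n$ is convex. The corresponding open set $W_n\subset W$ maps properly onto the affine toric variety of $P_n$, contracting $Z_n$ to the fixed point. Put
$$U_n=\{z\in W_n:|\chi^m(z)|<1\text{ for all nonzero }m\in P_n^\vee\cap N^\vee\}.$$
This is an open neighborhood of $Z_n$, and $U_n\cap\mathbb T=\operatorname{Log}^{-1}(\operatorname{int}P_n)$. Hence $U_n\cap U_{n'}=\emptyset$ when $|n-n'|\ge2$. Since $\varepsilon U_n=U_{n+1}$, the group $\Gamma$ acts freely and properly discontinuously on $U=\bigcup U_n$. The quotient $Y=U/\Gamma$ is normal, and it is smooth outside the compact connected curve $\bar Z=Z/\Gamma$.

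**Lemma 5.1.** *The curve $\bar Z$ can be contracted to a normal isolated singularity $(X,x_0)$.*

*Proof.* Let $\sigma$ be one of the faces $\langle1,\varepsilon\rangle$ and $\langle\eta,\varepsilon\eta\rangle$. Its primitive inner normal $m_3$ is positive on $\overline C\setminus\sigma$. Complete it to a basis $m_1,m_2,m_3$ of $N^\vee$ whose characters are coordinates on the chart of $\sigma$. Adding large multiples of $m_3$ makes $m_1$ and $m_2$ nonnegative on $C$ and positive on the two limit rays.

Let $A$ be the set of characters obtained from the two faces, and put
$$\Phi=\sum_{n\in\mathbb Z}\sum_{m\in A}|\chi^{m\circ\varepsilon^n}|^2.$$
For $x\in H$ and $m\in A$, the number $\langle m,\varepsilon^nx\rangle$ tends to $+\infty$ exponentially as $|n|\to\infty$. Fix $m_0\in N^\vee$ in the interior of $P_0^\vee$. For large $|n|$ we get $m\circ\varepsilon^n-|n|m_0\in P_0^\vee$, so $|\chi^{m\circ\varepsilon^n}|\le|\chi^{m_0}|^{|n|}$ on $U_0$.

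Thus $\Phi$ converges locally uniformly and descends to a plurisubharmonic function on $Y$. It vanishes exactly on $\bar Z$. It is strictly plurisubharmonic elsewhere, since the characters in the sum include coordinates on each chart.

In a relatively compact neighborhood of $\bar Z$, a small sublevel set of $\Phi$ is therefore strongly pseudoconvex, with maximal compact analytic set $\bar Z$. By Grauert's theorem [Gra62], its Remmert reduction contracts $\bar Z$ to a normal point and is an isomorphism elsewhere. ∎

### 5.2. The endomorphisms

Call $\xi\in N\cap H$ *admissible* if $\xi\cdot(C\setminus\{0\})\subset\operatorname{int}C$. This holds whenever $|s(\xi)|$ is small enough.

**Proposition 5.2.** *An admissible $\xi$ induces a dominant germ $f_\xi$ on $(X,x_0)$ with $c_\infty(f_\xi)=q(\xi)$.*

*Proof.* Multiplication by $\xi$ defines an isogeny of $\mathbb T$. It commutes with $\Gamma$ and preserves $U\cap\mathbb T=\operatorname{Log}^{-1}(\operatorname{int}C)$. So it descends to $(U\cap\mathbb T)/\Gamma$.

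Suppose that $z_j\in U_0\cap\mathbb T$ tends to $Z_0$. Then $\operatorname{Log}z_j\in P_0$ tends to infinity. After extraction, the direction of $\xi\operatorname{Log}z_j$ converges to a direction interior to some $P_n$. So the images of the $z_j$ tend to $Z_n$.

We thus have a holomorphic map, defined off a nowhere dense analytic subset of $(X,x_0)$, which tends to $x_0$ at $x_0$. By normality it extends to a germ $f_\xi$. This germ is generically a local isomorphism, hence dominant.

A function $\phi\in R$ lifts to a neighborhood of $Z_n$, where it has an expansion $\sum_{m\in P_n^\vee}a_m\chi^m$. For $w\in\operatorname{int}P_n$, put $\nu_w(\phi)=\min\{\langle m,w\rangle:a_m\ne0\}$. By uniqueness of Laurent expansions, this does not depend on $n$, and
$$\nu_{\varepsilon w}=\nu_w,\qquad(f_\xi)_*\nu_w=\nu_{\xi w}.$$

The function $w\mapsto\nu_w(\mathfrak m)/q(w)$ is continuous and positive on $\operatorname{int}C$, and invariant under $\Gamma\times\mathbb R_{>0}$. Modulo this group, $\xi C\setminus\{0\}$ is compact, so the function is bounded above and below there.

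Fix $w\in N\cap\operatorname{int}C$, so that $\nu_w$ is divisorial. For $n\ge1$, the number $\nu_w(\mathfrak a_n)=\nu_{\xi^nw}(\mathfrak m)$ lies between two fixed positive multiples of $q(\xi)^n$. We conclude by (1.2). ∎

*Proof of Theorem E.* The number $\theta$ is irrational. Otherwise $\varepsilon_1^i\varepsilon_2^j=1$ for some positive integers $i,j$. A Galois automorphism would turn this into a relation with positive exponents between $\varepsilon_1>1$ and $\varepsilon_3>1$, which is absurd.

The elements $\varepsilon$, $1+\varepsilon$ and $2+\varepsilon$ have norms $1$, $13$ and $41$. The last two generate primes of degree one above unramified rational primes. Their conjugates therefore generate distinct primes. It follows that the three corresponding ratios $x_1/x_2$ are multiplicatively independent.

The six exponentials theorem [Lan66, Ch. II] states the following. If $u_1,u_2,u_3$ are $\mathbb Q$-linearly independent, and so are $v_1,v_2$, then some $e^{u_iv_j}$ is transcendental. Apply it to the logarithms of the three ratios and to $(1,\theta)$. We find that $q(x)=x_2(x_1/x_2)^\theta$ is transcendental for one of the three elements $x$.

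Since $K$ is dense in $\mathbb R^3$, there is $\xi\in N\cap H$ with $|s(\xi)|$ so small that both $\xi$ and $\xi x$ are admissible. As $q(\xi x)=q(\xi)q(x)$, at least one of $c_\infty(f_\xi)$ and $c_\infty(f_{\xi x})$ is transcendental. ∎

## 6. Examples and remarks

### 6.1. A non-finite map with no smooth stable model

The surface $X=\{xy=z^2\}$ is toric, with cone generated by $(1,1)$ and $(1,3)$ in $\mathbb Z^2$. The non-finite germ
$$f(x,y,z)=(y^7z,\ xz,\ xy^4)$$
is the toric map with matrix $M=\left(\begin{smallmatrix}-1&3\\3&2\end{smallmatrix}\right)$. This matrix is known from the study of monomial maps [Fav03]. The eigenvaluation is the irrational monomial valuation with weight $(1,\frac{1+\sqrt5}2)$.

On any smooth model, its center $p$ has the local ring of a toric fixed point, given by a regular cone $\sigma$. Every exceptional prime is eventually sent to $p$. Geometric stability thus forces $f_\pi$ to be holomorphic at $p$, and so $M\sigma\subset\sigma$.

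In the basis spanning $\sigma$, the matrix $M$ would then have nonnegative entries. But $M\equiv2I\pmod3$, so its trace would be at least $4$, whereas it equals $1$. This completes the proof of Theorem A. It also shows that the nonnegativity used for irrational eigenvaluations in [GR21, §7.2] cannot always be arranged.

### 6.2. No linear recursion in dimension three

The linear recursions of [GR21, Theorem D] do not extend to $(\mathbb C^3,0)$. The argument is that of [HP07].

Let $f=(x^3y,y^3z,z^3x)$, and let $\nu$ be monomial with weights $(1,1,2)$. The weights of $f_*^n\nu$ are
$$\tfrac43\,4^n+B\,7^{n/2}\cos(n\vartheta+\psi+2\pi j/3),\qquad j=0,1,2.$$
Here $B>0$, and $\vartheta=\arg(5+i\sqrt3)$ is an irrational multiple of $\pi$. Their minimum is $\nu(\mathfrak a_n)$. It equals the first weight for infinitely many $n$, but not along any infinite arithmetic progression. By the Skolem–Mahler–Lech theorem, $\nu(\mathfrak a_n)$ does not eventually satisfy a linear recursion.

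### 6.3. Finite germs

Majidi-Zolbanin, Miasnikov and Szpiro [MMS13, Question 6] ask whether $c_\infty$ is an algebraic integer for endomorphisms of finite length of Noetherian local rings. Theorem C gives a positive answer for complex isolated normal singularities satisfying (H). We do not know whether Theorem E can be realized by a finite germ.
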